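\documentclass[11pt,letterpaper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\divf}{\operatorname{div}_f}

\title{Entropy, holonomy, and a dimension-free curvature estimate for the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

We prove that the Nash entropy of a Ricci flow, however large, bounds the full curvature tensor in $L^p$ of the conjugate heat kernel measure for every $p<1$. The constants are effective and independent of the dimension, and the bound is a power of the noncollapsing constant. In particular, an ancient solution with finite asymptotic entropy is of Type I in measure, with a bound that depends on the entropy alone. The proof uses no compactness theorem. It rests on a sharp gradient estimate for the Nash entropy and a sharp gap theorem for the Fisher information of the heat kernel.

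\tableofcontents

\section{Introduction}

Let $(M^n,g(t))$, $n\geq 2$, be a solution to the Ricci flow
\[
\frac{\partial}{\partial t}g(t)=-2Ric(g(t)).
\]
For a space-time point $z=(x,t)$, let $\nu_z^\tau$ be the conjugate heat kernel measure based at $z$ at time $t-\tau$, and let $N_z(\tau)\leq 0$ be the pointed Nash entropy. The definitions are recalled in section 2. The number $e^{N_z(\tau)}$ plays the role of the noncollapsing constant at scale $\sqrt\tau$. A basic question since the work of Perelman \cite{P} is how much of the geometry this single number controls.

Very small entropy forces regularity. This is the $\varepsilon$-regularity theorem of Hein and Naber \cite{HN} and Bamler \cite{Ba}. Its counterparts for ancient solutions are the gap theorems of Yokota \cite{Y} and Zhang \cite{Z}. For entropy that is merely finite, Zhang \cite{Z} proved that ancient solutions of bounded geometry are noncollapsed on all scales; see also Ma and Zhang \cite{MZ}. Bamler \cite{Bc} then showed that an entropy bound makes a flow regular at most points. He obtained space-time $L^p$ curvature bounds for $p<2$, parallel to those of Cheeger and Naber \cite{CN2} for Einstein manifolds. On time slices, $L^1$ bounds were proved by Fang and Li \cite{FL} in dimension four, and in \cite{L1} in every dimension. The constants in these estimates depend on the dimension and on the entropy through compactness arguments. They do not tell us whether the curvature of flows with a given entropy stays bounded as $n\to\infty$, or how fast it can grow with the entropy.

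Our main theorem answers both questions. Throughout, $|Rm|^2=\sum R_{ijkl}^2$ is the full Hilbert--Schmidt norm, with no normalizing factor.

\begin{theorem}\label{thm:main}
For every $p\in(0,1)$ there is a constant $\Lambda$, depending only on $p$, with the following property. For any Ricci flow of any dimension, any $z=(x,t)$, any $\tau>0$ such that the flow is defined on $[t-\Lambda\tau,t]$, and any $L>0$,
\begin{equation}\label{eq:main}
\nu_z^\tau\big(\{\,y:\ \tau|Rm|(y,t-\tau)>L\,\}\big)\leq L^{-p}\,e^{-\Lambda N_z(\Lambda\tau)}.
\end{equation}
For the static flow on a hyperk\"ahler manifold, the same holds for every $p\in(0,2)$.
\end{theorem}

The exponential dependence on the entropy cannot be avoided. On the product of a Ricci-flat K3 surface with $\mathbb{R}^{n-4}$, the typical size of $\tau|Rm|$ is comparable to $e^{-N_z(\tau)/2}$ for large $\tau$. In the hyperk\"ahler case the exponent cannot exceed $2$, as the Eguchi--Hanson metric shows. For general flows our range of $p$ is smaller than the space-time range known in a fixed dimension, and we do not know whether the larger range holds uniformly in $n$.

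For an ancient solution, let $\bar W(z)=\lim_{\tau\to\infty}N_z(\tau)$ be the asymptotic entropy. By \cite{Z}, this is also the limit of Perelman's pointed entropy.

\begin{corollary}\label{cor:ancient}
For every $p\in(0,1)$ there is $C=C(p)$ such that every ancient solution, of any dimension, with $\bar W(z)\geq-\beta$ satisfies
\[
\int_M(\tau|Rm|)^p\,d\nu_z^\tau\leq Ce^{C\beta}\qquad\text{for all }\tau>0.
\]
\end{corollary}

The theorem also says something new about Einstein manifolds.

\begin{corollary}\label{cor:einstein}
For every $p\in(0,1)$ there is $C=C(p)$ with the following property. Let $(M^n,g)$ be closed with $Ric=(n-1)g$, and let $\Theta=\Vol(M)/\Vol(S^n)$. Then
\[
\frac{1}{\Vol(M)}\int_M|Rm|^p\,dg\leq C\Theta^{-C}n^p,
\qquad
\int_{Gr_2(TM)}|\sec-1|^p\leq C\Theta^{-C}n^{-p},
\]
where the bundle of tangent $2$-planes carries its natural probability measure.
\end{corollary}

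For comparison, the unit sphere has $|Rm|=\sqrt{2n(n-1)}$. The second inequality gives a universal $c>0$ such that, if $n\to\infty$ and $\Theta\geq n^{-c}$, the sectional curvature converges to $1$ in measure.

The proof of Theorem \ref{thm:main} has two main ingredients. The first concerns the dependence of the entropy on its base point.

\begin{theorem}\label{thm:gradient}
On every Ricci flow,
\[
|\nabla_xN_{(x,t)}(\tau)|^2\leq-\frac{\partial}{\partial\tau}N_{(x,t)}(\tau).
\]
\end{theorem}

Earlier gradient estimates are in \cite{HN}, \cite{Z} and \cite[Theorem 5.9]{Ba}. The last of these has right-hand side $\frac n{2\tau}-\inf R$, and follows from Theorem \ref{thm:gradient} by (\ref{eq:a}) below. The advantage of the new right-hand side is that its integral over all scales is the entropy itself.

The second ingredient concerns the \emph{Fisher defect}
\[
D_z(\tau)=n-2\tau\int_M|\nabla_x\log K|^2\,d\nu_z^\tau,
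\]
where $K$ is the heat kernel. It is nonnegative by \cite[Proposition 4.2]{Ba}, and it is the trace of a tensor studied by Chow and Koirala \cite{CK}. It should be thought of as the number of directions in which the flow fails to split.

\begin{theorem}\label{thm:gap}
For every $\delta\in(0,1)$ there is $\eta>0$, depending only on $\delta$, such that on every oriented Ricci flow
\[
N_z(\tau)\leq-\delta\quad\text{and}\quad\tau|N_z'(\tau)|\leq\eta
\qquad\text{imply}\qquad D_z(\tau)\geq2-\delta.
\]
On a hyperk\"ahler manifold they imply $D_z(\tau)\geq4-\delta$. Moreover, every ancient solution with $\bar W(z)>-\infty$ that is not Euclidean space satisfies $\liminf_{\tau\to\infty}D_z(\tau)\geq2$.
\end{theorem}

The value $2$ is attained by the shrinking $S^2\times\mathbb{R}^{n-2}$. The flat $S^1\times\mathbb{R}^{n-1}$, on which $D_z\to1$, shows that finiteness of the entropy is needed. In a fixed dimension there is a related criterion in \cite[Theorem 8.6]{CK}, based on \cite{Bc}. Our proof measures the holonomy of Brownian paths and uses the fact that a rotation cannot move just one direction.

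Unless otherwise stated, manifolds are connected and flows are defined on intervals that are open on the left. As in \cite{Z}, every flow is complete and has bounded geometry on compact time intervals: the curvature is bounded and the volumes of unit balls are bounded below. This is automatic if $M$ is closed, and these bounds enter none of our constants. A constant is called \emph{universal} if it depends on nothing, and in particular not on $n$.

The paper is organized as follows. In section 2 we recall the entropy formulas and stochastic parallel transport. In section 3 we prove Theorem \ref{thm:gradient} and compare the entropy with the Fisher defect and with holonomy. In section 4 we prove Theorem \ref{thm:gap} and the $\varepsilon$-regularity statement that we need. In section 5 we combine these results into one supersolution of the heat equation, which gives Theorem \ref{thm:main}.

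\section{Preliminaries}

Fix $z=(x,t)$. Write the conjugate heat kernel and its measure as
\[
K=K(z;\,\cdot\,,t-\tau)=(4\pi\tau)^{-\frac n2}e^{-f},\qquad d\nu=d\nu_z^\tau=K\,dg(t-\tau).
\]
The pointed Nash entropy is $N_z(\tau)=\int f\,d\nu-\frac n2$. It is convenient to work with
\[
h_z(\tau)=-N_z(\tau),\qquad a_z(\tau)=\tau h_z'(\tau),\qquad S=Ric+\nabla^2f-\frac g{2\tau}.
\]
Perelman's entropy formula gives $h_z(0+)=0$ and
\begin{equation}\label{eq:a}
a_z(\tau)=\frac n2-\tau\int(|\nabla f|^2+R)\,d\nu,\qquad
\tau a_z(\tau)=2\int_0^\tau\sigma^2\int|S|^2\,d\nu_z^\sigma\,d\sigma;
\end{equation}
see \cite{HN} or \cite[Lemma 2.2]{Z}. Thus $h_z$ and $\tau a_z$ are nonnegative and nondecreasing. Consequently, for $\sigma\leq\tau$,
\begin{equation}\label{eq:scales}
a(\sigma)\leq\frac\tau\sigma a(\tau),\qquad
h(\tau)-h(\sigma)\leq\Big(\frac\tau\sigma-1\Big)a(\tau),\qquad
a(\tau)\leq2\big(h(2\tau)-h(\tau)\big).
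\end{equation}
If $h_z\equiv0$, then the flow is Euclidean space \cite[Lemma 2.2]{Z}.

Let $\Box=\partial_t-\Delta$. For a fixed time $s$, put $h^s(x,t)=h_{(x,t)}(t-s)$. As $K$ solves the heat equation in its base point, $\Box(K\log K)=-|\nabla_xK|^2/K$. This gives the first of the identities
\begin{equation}\label{eq:boxh}
\Box h^s=\frac{D_z(\tau)}{2\tau},\qquad\partial_sh^s=-\frac{a_z(\tau)}\tau,\qquad\tau=t-s,
\end{equation}
which is from \cite[Theorem 5.9]{Ba}.

On tensors, $\Box$ means $\nabla_t-\Delta$, where $\nabla_t$ is Uhlenbeck's metric time derivative. For a vector field, $\nabla_tV=\partial_tV-Ric(V)$. The standard evolution equations \cite{CLN} give $\Box\nabla u=\nabla\Box u$ for every function $u$, and
\begin{equation}\label{eq:evol}
|\Box Rm|\leq8|Rm|^2,\qquad|\Box\nabla^2u|\leq2|Rm||\nabla^2u|\quad\text{if }\Box u=0.
\end{equation}
The constants are universal because each reaction term contracts one tensor against another, with no trace inside a single factor. We write $\divf=e^f\operatorname{div}(e^{-f}\,\cdot\,)$.

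We use Brownian motion on the flow, as constructed in \cite{ACT}; see also \cite[section 3]{HaN}. Starting from $z$, there are:
\begin{itemize}
\item a Markov process $z_\sigma=(X_\sigma,t-\sigma)$, where $X_\sigma$ has law $\nu_z^\sigma$;
\item the parallel transports $U_\sigma:(T_xM,g(t))\to(T_{X_\sigma}M,g(t-\sigma))$, which are isometries;
\item the driving Brownian motion $B_\sigma$ in $T_xM$, which has covariance $2\sigma I$.
\end{itemize}
For a tensor field $A$, It\^o's formula reads
\begin{equation}\label{eq:ito}
d\big(U_\sigma^{-1}A(z_\sigma)\big)=U_\sigma^{-1}\nabla_{U_\sigma dB_\sigma}A-U_\sigma^{-1}\Box A\,d\sigma.
\end{equation}
In particular, a positive function $u$ with $\Box u\geq0$ gives a supermartingale $u(z_\sigma)$.

Define the averaged parallel transport and the \emph{holonomy defect} by
\[
\Pi_\tau=\E[\,U_\tau\mid X_\tau\,],\qquad
H_z(\tau)=\E|U_\tau-\Pi_\tau|^2=\int\tr Q_\tau\,d\nu,\qquad Q_\tau=I-\Pi_\tau\Pi_\tau^T.
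\]
Here and below, $|\cdot|$ is the Hilbert--Schmidt norm. Note that $0\leq Q_\tau\leq I$. Stochastic parallel transport has been used to study the Yang--Mills flow by Arnaudon, Bauer and Thalmaier \cite{ABT}.

\begin{lemma}\label{lem:bismut}
Let $e\in T_xM$ be a unit vector, and let $V=\Pi_\tau e$. Then $|V|\leq1$, and
\begin{enumerate}[(1)]
\item $\frac d{d\tau}\int|V|^2d\nu=-2\int|\nabla V|^2d\nu$;
\item $\langle\nabla_x\log K,e\rangle=-\divf V$;
\item $2\tau D_z(\tau)=\E\big|B_\tau-\E[B_\tau\mid X_\tau]\big|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eq:ito}), a bounded vector field with $\Box Z=0$ satisfies $\langle Z(z),e\rangle=\int\langle Z,V\rangle d\nu$. So $K\Pi$ is the fundamental solution of $\Box$ on vector fields. Hence $V$ is smooth and $(-\nabla_t-\Delta+R)(KV)=0$. Equivalently, $\Box V=-2\divf\nabla V$. Since $\frac d{d\tau}\int u\,d\nu=-\int\Box u\,d\nu$, this gives (1).

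If $\Box u=0$, then $U_\sigma^{-1}\nabla u$ is a martingale and $u(z_\tau)=u(z)+\int_0^\tau\langle U_\sigma^{-1}\nabla u,dB_\sigma\rangle$. We obtain Bismut's formulas
\[
\int u\,\nabla_x\log K\,d\nu=\nabla u(z)=\E[U_\tau^{-1}\nabla u]=\frac1{2\tau}\E[u(z_\tau)B_\tau].
\]
The function $u(\cdot,t-\tau)\in C_0^\infty(M)$ is arbitrary. This gives (2), and also $\E[B_\tau\mid X_\tau]=2\tau\nabla_x\log K$. Now (3) follows from $\E|B_\tau|^2=2n\tau$.
\end{proof}

By (1), $H_z$ is nondecreasing. By (3), $2\tau D_z(\tau)$ is the least mean-square error with which $B_\tau$ can be recovered from the endpoint $X_\tau$. The best estimator provides almost linear coordinates. These are the functions used to build splitting maps in \cite{CK}.

\begin{lemma}\label{lem:coordinates}
Let $u:M\times[t-\tau,t]\to T_xM$ solve the heat equation with $u(\cdot,t-\tau)=\E[B_\tau\mid X_\tau=\cdot\,]$. Then $J_\sigma=du(z_\sigma)\circ U_\sigma$ is a martingale, and
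\[
\E|J_\sigma-I|^2\leq2D_z(\tau)\quad\text{for }\sigma\leq\frac\tau2,\qquad
\int_0^{\tau/2}\E|\nabla^2u|^2(z_\sigma)\,d\sigma\leq D_z(\tau).
\]
\end{lemma}

\begin{proof}
We have $u(z)=0$, so $u(z_\tau)-B_\tau=\int_0^\tau(J_\sigma-I)\,dB_\sigma$. It\^o's isometry gives $\int_0^\tau\E|J_\sigma-I|^2d\sigma=\tau D_z(\tau)$. By (\ref{eq:ito}), the integrand equals $|J_0-I|^2+2\int_0^\sigma\E|\nabla^2u|^2$, which is nondecreasing. Both estimates follow.
\end{proof}

\textbf{Remark.} When $M$ is noncompact, the computations are justified in the usual way; compare \cite[section 2]{Z} and \cite{MZ}. The heat kernel has two-sided Gaussian bounds \cite[chapter 26]{C3}. Together with local gradient and interior estimates, these show that $f$, $\Pi$, the map $u$ above, and their derivatives grow at most polynomially in space, locally uniformly in $\tau>0$. Volumes grow at most exponentially, so there are no boundary terms at infinity. Also, $h^s$ is bounded on bounded time intervals and tends to $0$ locally uniformly as $t\downarrow s$.

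\section{Estimates on the Nash entropy}

We begin with the gradient estimate, which in our notation reads
\begin{equation}\label{eq:gradient}
|\nabla h^s|^2\leq-\partial_sh^s=\frac a\tau.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gradient}]
Let $w=\tau(2\Delta f-|\nabla f|^2+R)+f-n$. The conjugate heat equation gives $\Box(\tau f)=-w-\frac n2$. The contracted Bianchi identity gives $\nabla w=2\tau\divf S$. Hence
\[
\Box\nabla(\tau f)=-2\tau\divf S.
\]
Let $e$ and $V$ be as in Lemma \ref{lem:bismut}. Taking expectations in (\ref{eq:ito}), we find
\[
\frac d{d\tau}\int\langle\nabla(\tau f),V\rangle\,d\nu=2\tau\int\langle\divf S,V\rangle\,d\nu=-2\tau\int\langle S,\nabla V\rangle\,d\nu.
\]
The integral being differentiated tends to $0$ as $\tau\to0$, because $\tau^2\int|\nabla f|^2d\nu\to0$ by (\ref{eq:a}). On the other hand, Lemma \ref{lem:bismut}(2) gives
\[
\langle\nabla_xN,e\rangle=\int f\,\langle\nabla_x\log K,e\rangle\,d\nu=\int\langle\nabla f,V\rangle\,d\nu.
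\]
By the Cauchy--Schwarz inequality, (\ref{eq:a}) and Lemma \ref{lem:bismut}(1),
\[
\tau^2\langle\nabla_xN,e\rangle^2\leq\Big(2\int_0^\tau\sigma^2\int|S|^2d\nu\,d\sigma\Big)\Big(2\int_0^\tau\int|\nabla V|^2d\nu\,d\sigma\Big)\leq\tau a_z(\tau).\qedhere
\]
\end{proof}

\textbf{Remark.} The constant $1$ in Theorem \ref{thm:gradient} is optimal. The Eguchi--Hanson metric blows down to $\mathbb{R}^4/\{\pm1\}$, where $N=-\log2+\frac{|x|^2}{4\tau}+O(|x|^4/\tau^2)$. There the ratio of the two sides tends to $1$ as $x\to0$.

\begin{corollary}\label{cor:super}
For every $\lambda>0$, the process
\[
\exp\big(\lambda h_{z_\sigma}(\tau-(1+\lambda)\sigma)\big),\qquad0\leq\sigma<\frac\tau{1+\lambda},
\]
is a supermartingale.
\end{corollary}

\begin{proof}
Let $v=h^{s(t)}(x,t)$, where $s'(t)=-\lambda$. By (\ref{eq:boxh}) and (\ref{eq:gradient}), we have $\Box v\geq\lambda|\nabla v|^2$. That is, $\Box e^{\lambda v}\geq0$.
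\end{proof}

The next two results show that the entropy is small whenever the holonomy defect and the slope $a$ are small.

\begin{lemma}\label{lem:DH}
The following hold.
\begin{enumerate}[(1)]
\item $\tau D_z(\tau)\geq\sigma D_z(\sigma)+(\tau-\sigma)H_z(\sigma)$ for $\sigma<\tau$.
\item $\tau D_z(\tau)\geq(\tau-\sigma)\,\E D_{z_\sigma}(\tau-\sigma)$ for $\sigma<\tau$.
\item $D_z(\tau)\leq6\big(a_z(2\tau)+H_z(2\tau)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split the path at time $\sigma$. Then
\begin{equation}\label{eq:split}
B_\tau=B_\sigma+U_\sigma^TB',\qquad U_\tau=U'U_\sigma,
\end{equation}
where $B'$ and $U'$ belong to the continuation from $z_\sigma$. Given $X_\sigma$, the continuation is independent of the past. Conditioning on more information can only decrease the error in Lemma \ref{lem:bismut}(3).

If we condition on the whole continuation, including $X_\sigma$, the error is
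\[
(B_\sigma-\E[B_\sigma\mid X_\sigma])+(U_\sigma-\Pi_\sigma)^TB'.
\]
Given the past, $B'$ has mean zero and covariance $2(\tau-\sigma)I$. This proves (1). If instead we condition on the past and on $X_\tau$, the error is $U_\sigma^T(B'-\E[B'\mid X_\sigma,X_\tau])$. This proves (2), which also follows from the square identity in \cite{CK}.

For (3), apply the weighted Bochner formula
\[
\int(\divf V)^2d\nu=\int\big(\nabla_iV_j\nabla_jV_i+(Ric+\nabla^2f)(V,V)\big)d\nu
\]
to $V^\alpha=\Pi_\tau e_\alpha$, and sum over an orthonormal basis $e_\alpha$. We have $\sum V^\alpha\otimes V^\alpha=I-Q_\tau$, and $2\tau\int(R+\Delta f)d\nu=n-2a$ by (\ref{eq:a}). Hence Lemma \ref{lem:bismut}(2) gives
\[
D=2a+H+2\tau\int\langle S,Q_\tau\rangle\,d\nu-2\tau\sum_\alpha\int\nabla_iV^\alpha_j\nabla_jV^\alpha_i\,d\nu.
\]
Now $2\tau\langle S,Q_\tau\rangle\leq\tau^2|S|^2+\tr Q_\tau$ and $H'=2\sum\int|\nabla V^\alpha|^2d\nu$. Therefore
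\[
D\leq2a+2H+\tfrac12(\tau a)'+\tau H'.
\]
Integrate over $[\tau,2\tau]$, using that $\tau D$, $\tau a$ and $H$ are nondecreasing. We get
\[
(\log2)\,D(\tau)\leq(4\log2+1)\,a(2\tau)+4H(2\tau),
\]
which implies (3).
\end{proof}

The following proposition plays the role of Colding's volume convergence theorem \cite{Co}. For a fixed dimension, compare \cite[section 8]{CK}.

\begin{proposition}\label{prop:volume}
If $a_z(\tau)+D_z(\tau)\leq\eta\leq\frac1{16}$, then $h_z(\tau)\leq12\sqrt\eta$.
\end{proposition}

\begin{proof}
Assume $t=0$ and $\tau=1$. Take $u$ and $J$ from Lemma \ref{lem:coordinates}, and put $\omega(\sigma)=\E|\nabla^2u|^2(z_\sigma)$. Let $T$ be the first time at which $|J_\sigma-I|\geq\frac12$. By Lemma \ref{lem:coordinates} and Doob's inequality,
\[
\int_0^{1/2}\omega\leq\eta,\qquad\Prob\big(T\leq\tfrac12\big)\leq8\eta.
\]
For $\sigma<\rho\leq\frac12$ we have
\[
u(z_\rho)-u(z_\sigma)=du(z_\sigma)B'+\int_\sigma^\rho(J_r-J_\sigma)\,dB_r,
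\]
where $B'=U_\sigma(B_\rho-B_\sigma)$ drives the continuation from $z_\sigma$. The last integral has mean square at most $4(\rho-\sigma)\int_\sigma^\rho\omega$. On $\{\sigma<T\}$, the inverse of $du(z_\sigma)$ has operator norm at most $2$. Using $du(z_\sigma)^{-1}(u(z_\rho)-u(z_\sigma))$ as an estimator of $B'$, we obtain
\begin{equation}\label{eq:stopped}
\E\big[D_{z_\sigma}(\rho-\sigma);\ \sigma<T\big]\leq8\int_\sigma^\rho\omega.
\end{equation}

It\^o's formula for $h^{-\rho}$, stopped at $T$, and (\ref{eq:boxh}) give
\[
h_z(\rho)=\int_0^\rho\frac{\E[D_{z_\sigma}(\rho-\sigma);\ \sigma<T]}{2(\rho-\sigma)}\,d\sigma+\E\big[h_{z_T}(\rho-T);\ T<\rho\big].
\]
By (\ref{eq:stopped}), the first term is at most $\int_0^\rho\frac4b\int_{\rho-b}^\rho\omega\,db$. By Fubini's theorem, its average over $\rho\in[\frac14,\frac12]$ is at most $8\eta$. Fix a $\rho$ in this interval for which it is at most $8\eta$.

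For the second term, Corollary \ref{cor:super} with $\lambda=1$ and the monotonicity of $h$ give
\[
\E\big[e^{h_{z_T}(\rho-T)};\ T<\rho\big]\leq e^{h_z(2\rho)}\leq e^{h_z(1)}.
\]
Let $q=\Prob(T<\rho)\leq8\eta$. By Jensen's inequality, the second term is at most
\[
qh_z(1)+q\log\frac1q\leq\frac12h_z(1)+\sqrt{8\eta}.
\]
Finally, $h_z(1)\leq h_z(\rho)+3\eta$ by (\ref{eq:scales}). Thus $h_z(1)\leq22\eta+2\sqrt{8\eta}\leq12\sqrt\eta$.
\end{proof}

\section{Fundamental gap and regularity theorems}

For an oriented flow we set $k=2$. For the static flow on a hyperk\"ahler manifold we may instead set $k=4$. The meaning of $k$ enters only through the following lemma.

\begin{lemma}\label{lem:rotation}
For $\sigma<\tau$,
\[
H_z(\tau)-H_z(\sigma)\geq\E\Big[\Big(1-\frac{\tr Q_\sigma}k\Big)_+H_{z_\sigma}(\tau-\sigma)\Big].
\]
\end{lemma}

\begin{proof}
In the notation of (\ref{eq:split}), let $\Pi'=\E[U'\mid X_\sigma,X_\tau]$. Then $\E[U_\tau\mid X_\sigma,X_\tau]=\Pi'\Pi_\sigma$. Hence
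\[
\E|\Pi_\tau|^2\leq\E|\Pi'\Pi_\sigma|^2=\E|\Pi_\sigma|^2-\E|(U'-\Pi')\Pi_\sigma|^2.
\]
Let $U''$ be a conditionally independent copy of $U'$ given $(X_\sigma,X_\tau)$. Put
\[
O=(U')^{-1}U'',\qquad P=(U'-U'')^T(U'-U'')=2I-O-O^T.
\]
Since $H_z=n-\E|\Pi|^2$, we obtain
\[
H_z(\tau)-H_z(\sigma)\geq\tfrac12\E\tr\big(P(I-Q_\sigma)\big),\qquad
\tfrac12\E[\tr P\mid X_\sigma]=H_{z_\sigma}(\tau-\sigma).
\]
Parallel transport preserves the orientation, so $O\in SO(n)$. The nonzero eigenvalues of $P$ therefore come in equal pairs. In the hyperk\"ahler case $P$ is quaternionic linear, so their multiplicities are divisible by four. In either case $0\leq P\leq\frac1k(\tr P)I$. It follows that
\[
\tr\big(P(I-Q_\sigma)\big)\geq\Big(1-\frac{\tr Q_\sigma}k\Big)_+\tr P.\qedhere
\]
\end{proof}

Thus the holonomy defect keeps growing until it reaches $k$, provided new holonomy appears at each scale. We now show that a nontrivial and nearly constant entropy supplies this holonomy.

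\begin{proof}[Proof of Theorem \ref{thm:gap}]
Assume $\tau=1$. Define
\[
c=10^{-4}\delta^2,\qquad\theta=10^{-8}\delta^3,\qquad
\rho_j=\frac\delta{32}\Big(\frac\theta3\Big)^j,\qquad
m=\Big\lceil\frac{64}{c\delta}\Big\rceil,\qquad\eta=\theta\rho_m.
\]
Suppose that $h_z(1)\geq\delta$ and $a_z(1)\leq\eta$, but $D_z(1)<k-\delta$. By Lemma \ref{lem:DH}(1),
\begin{equation}\label{eq:Hsmall}
H_z(\sigma)\leq k-\frac\delta2\qquad\text{for }\sigma\leq\frac\delta8.
\end{equation}

\begin{claim}
If $\rho_m\leq\rho\leq\rho_0$, then $H_z(3\rho)-H_z(\theta\rho)\geq c\delta/16$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $\sigma=\theta\rho$ and $y=z_\sigma$. By (\ref{eq:scales}), we have $a_z\leq\theta$ on $[\rho,1]$ and $h_z(1)-h_z(\rho)\leq\theta$. Lemma \ref{lem:DH}(3) and (\ref{eq:Hsmall}) give $D_z(\sigma+\rho)\leq30$. Then Lemma \ref{lem:DH}(2) gives $\E D_{z_r}(\sigma+\rho-r)\leq60$ for $r\leq\sigma$. Integrating (\ref{eq:boxh}) over this time, we find
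\begin{equation}\label{eq:lower}
\E h_y(\rho)\geq h_z(\sigma+\rho)-30\theta\geq h_z(1)-31\theta.
\end{equation}
In the other direction, Corollary \ref{cor:super} gives
\begin{equation}\label{eq:upper}
\E e^{h_y(\rho)}\leq\E e^{h_y(4\rho)}\leq e^{h_z(4\rho+2\sigma)}\leq e^{h_z(1)}.
\end{equation}
So $\xi=h_y(\rho)-h_z(1)$ satisfies $\E(e^\xi-1-\xi)\leq31\theta$. The integrand is nonnegative, and it is at least $\delta^2/12$ when $\xi\leq-\delta/2$. Therefore
\[
\Prob\big(h_y(\rho)<\delta/2\big)\leq372\,\theta\delta^{-2}.
\]
By (\ref{eq:scales}), (\ref{eq:lower}), (\ref{eq:upper}) and Jensen's inequality, we also have
\[
\E a_y(2\rho)\leq2\,\E\big(h_y(4\rho)-h_y(\rho)\big)\leq62\,\theta.
\]
Hence $h_y(\rho)\geq\delta/2$ and $a_y(2\rho)\leq c$ outside an event of probability at most $372\theta\delta^{-2}+62\theta/c\leq\delta/16$.

Outside that event we must have $H_y(2\rho)>c$. Otherwise (\ref{eq:scales}) and Lemma \ref{lem:DH}(3) would give $a_y(\rho)+D_y(\rho)\leq14c$, and Proposition \ref{prop:volume} would give $h_y(\rho)\leq12\sqrt{14c}<\delta/2$.

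By (\ref{eq:Hsmall}), the function $(1-\frac1k\tr Q_\sigma)_+\leq1$ has mean at least $\delta/8$. Lemma \ref{lem:rotation} now yields
\[
H_z(\sigma+2\rho)-H_z(\sigma)\geq c\Big(\frac\delta8-\frac\delta{16}\Big),
\]
and the Claim follows because $H_z$ is nondecreasing.
\end{proof}

Since $\theta\rho_j=3\rho_{j+1}$, summing the Claim over $j=0,\dots,m$ gives $H_z(3\rho_0)>4$. This contradicts (\ref{eq:Hsmall}) and proves the first two assertions.

Now consider an oriented ancient solution with $\bar W(z)>-\infty$. By (\ref{eq:scales}), $a_z(\tau)\to0$. If $\liminf D_z<2$, the first assertion shows that $\lim h_z\leq\delta$ for every small $\delta$. Hence $h_z\equiv0$ and the flow is Euclidean.

If $M$ is not orientable, pass to its orientation cover. This does not increase $h$, because the heat kernel of $M$ is the sum of that of the cover over a fiber; compare \cite[section 3]{Z}. It does not increase $D$ either, by Lemma \ref{lem:bismut}(3). So $\liminf D_z<2$ would make the cover Euclidean. This is impossible, since every isometric involution of $\mathbb{R}^n$ has a fixed point.
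\end{proof}

We also need the $\varepsilon$-regularity theorem of \cite{HN} and \cite{Ba} with universal constants. We use the usual point picking, with cutoff functions made from the entropy, and replace the limiting argument by a direct estimate.

\begin{proposition}\label{prop:eps}
There are universal constants $\varepsilon_0\in(0,1)$ and $C_0$ such that $h_z(\tau)\leq\varepsilon_0$ implies $\tau|Rm|(z)\leq C_0$.
\end{proposition}

\begin{proof}
In this proof $C$ denotes universal constants.

\begin{claim}
There is a universal $\varepsilon_1\in(0,1)$ with the following property. Let $z=(x,0)$, and let $\zeta:M\times[-1,0]\to[0,1]$ be a $C^2$ function with
\[
\zeta(z)=1,\qquad|\nabla\zeta|\leq1,\qquad\Box\zeta\leq1.
\]
If $|Rm|(z)=1$ and $|Rm|\leq16$ on $\{\zeta>0\}$, then $h_z(1)\geq\varepsilon_1$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $A$ be either $Rm$ or the Hessian of a vector-valued solution of the heat equation. By (\ref{eq:evol}),
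\begin{equation}\label{eq:cacc}
\Box(\zeta^2|A|^2)\leq-\zeta^2|\nabla A|^2+C|A|^2\mathbf{1}_{\{\zeta>0\}}.
\end{equation}
Taking $A=Rm$ gives a universal $\sigma_0\in(0,1)$ such that
\begin{equation}\label{eq:Rmlower}
\int\zeta^2|Rm|^2\,d\nu_z^\sigma\geq\frac12\qquad\text{for }\sigma\leq\sigma_0.
\end{equation}
By (\ref{eq:boxh}),
\[
h_z(\sigma_0)=\int_0^{\sigma_0}\frac{\E D_{z_\sigma}(\sigma_0-\sigma)}{2(\sigma_0-\sigma)}\,d\sigma.
\]
So we can fix $\sigma\leq\sigma_0/2$ such that $\E D_{z_\sigma}(\rho)\leq4h_z(1)$, where $\rho=\sigma_0-\sigma$.

For a point $y$ at time $-\sigma$, let $u$ and $J$ be given by Lemma \ref{lem:coordinates} with base point $y$ and scale $\rho$. Choose $\rho'\in[\rho/4,\rho/2]$ with $\int|\nabla^2u|^2d\nu_y^{\rho'}\leq4D_y(\rho)/\rho$. Integrating (\ref{eq:cacc}) with $A=\nabla^2u$ over $[0,\rho']$ gives
\[
\int_0^{\rho/4}\int\zeta^2|\nabla^3u|^2\,d\nu_y^r\,dr\leq CD_y(\rho).
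\]
The Ricci identity gives $|du\circ Rm|\leq2|\nabla^3u|$. Hence, along Brownian paths from $y$ and wherever $\zeta>0$,
\[
|Rm|\leq|du\circ Rm|+|J-I|\,|Rm|\leq2|\nabla^3u|+16|J-I|.
\]
Using Lemma \ref{lem:coordinates} again, we obtain
\[
\int_0^{\rho/4}\int\zeta^2|Rm|^2\,d\nu_y^r\,dr\leq CD_y(\rho).
\]
Average this over $y=z_\sigma$. The Markov property and (\ref{eq:Rmlower}) give $\rho/8\leq Ch_z(1)$. As $\rho\geq\sigma_0/2$, the Claim follows.
\end{proof}

Let $\varepsilon_0=\varepsilon_1/2$, and assume $z=(x,0)$ and $\tau=3$. On $M\times[-1,0]$ define
\[
\phi=\int_{-3}^{-2}\chi(h^s)\,ds,\qquad\chi(r)=\Big(1-\frac r{\varepsilon_1}\Big)_+^3.
\]
Then $0\leq\phi\leq1$ and $\phi(z)\geq\frac18$. Since $\chi$ is convex and nonincreasing, $\Box\phi\leq0$. By (\ref{eq:gradient}),
\[
|\nabla\phi|^2\leq\int_{-3}^{-2}|\chi'(h^s)|\,ds\int_{-3}^{-2}\partial_s\big(\chi(h^s)\big)\,ds\leq\frac3{\varepsilon_1}.
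\]
Let $G=\sup\,(t+1)\phi^2|Rm|$ over $M\times[-1,0]$, and suppose $G\geq4$. Pick $z'=(x',t')$ at which this function is at least $G/2$, and let $q=|Rm|(z')$. Then $q^{-1}\leq(t'+1)/2$, and
\[
|Rm|\leq16q\qquad\text{on }\{\phi\geq\phi(z')/2,\ t'-q^{-1}\leq t\leq t'\}.
\]
Fix a smooth nondecreasing function $\gamma$ that vanishes on $[0,\frac12]$ and equals $1$ on $[1,\infty)$. Then $\zeta=\gamma(\phi/\phi(z'))$ satisfies
\[
\max\{|\nabla\zeta|^2,\Box\zeta\}\leq\frac C{\phi(z')^2}\leq\frac{2Cq}G.
\]
If $G\geq2C$, the Claim applies after parabolic rescaling by $q$, and gives $h_{z'}(q^{-1})\geq\varepsilon_1$. But $\phi(z')>0$ implies $h_{z'}(1)<\varepsilon_1$, a contradiction. So $G$ is universally bounded, and $|Rm|(z)\leq64G$.
\end{proof}

\section{Proof of the curvature estimates}

The guiding principle is that of the quantitative stratification of Cheeger and Naber \cite{CN1}: a bounded monotone quantity is nearly constant at most scales. Their covering argument has constants that grow with the dimension. We replace it by a supersolution of the heat equation.

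\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to the orientation cover does not change the left-hand side of (\ref{eq:main}) and does not increase $h$. So we may assume that $M$ is oriented. Let $k$ be as in section 4, and let $p<k/2$. Choose $\delta\in(0,\frac14)$ so that
\[
\alpha:=\frac k2(1-4\delta)\geq p+3\delta.
\]
Let $\eta$ be the constant of Theorem \ref{thm:gap} for $\delta'=\delta\varepsilon_0/3$. Put
\[
\ell=\max\Big\{\frac2{\delta\eta},\ \frac{12}{\varepsilon_0\delta^2},\ C_0\Big\},\qquad
\lambda=(1-\delta)^2\ell,\qquad\Lambda=2(1+\ell).
\]

We may assume $L>1$. Let $r=1/L$. Rescale so that $\tau=1$, and shift time so that $z$ lies at time $1+r$. On $M\times[r,1+r]$ define
\[
v=h^{-\ell t},\qquad
\Psi=\int_t^{1+r}\psi(h^{-\ell b})\,\frac{db}b,\qquad
F=\lambda v+\alpha\Psi+3\delta\log t,
\]
where $\psi(h)=1-(1-h/\varepsilon_0)_+^3$. The function $\Psi$ counts the scales at which the entropy is not small. We shall show that $\Box F\geq|\nabla F|^2$.

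Write $D$ and $a$ for their values at $(x,t)$ and scale $(1+\ell)t$. By (\ref{eq:boxh}) and (\ref{eq:gradient}),
\[
\Box v=\frac{D/2+\ell a}{(1+\ell)t},\qquad|\nabla v|^2\leq\frac a{(1+\ell)t}.
\]
Since $\ell/(1+\ell)\geq1-\delta$, it follows that
\begin{equation}\label{eq:v}
\lambda\Box v-\frac{\lambda^2}{1-\delta}|\nabla v|^2\geq\frac{(1-\delta)^3}t\Big(\frac D2+\delta\ell a\Big).
\end{equation}

The function $\psi$ is concave and nondecreasing, so $\Box\Psi\geq-\psi(v)/t$. By (\ref{eq:gradient}) we have $|\nabla h^{-\ell b}|^2\leq\ell^{-1}\partial_bh^{-\ell b}$. The Cauchy--Schwarz inequality then gives
\[
|\nabla\Psi|^2\leq\int_t^{1+r}\psi'(h^{-\ell b})\,\frac{db}{b^2}\cdot\frac1\ell\int_t^{1+r}\partial_b\big(\psi(h^{-\ell b})\big)\,db\leq\frac3{\varepsilon_0\ell t}.
\]
As $\alpha\leq2$, the choice of $\ell$ yields
\begin{equation}\label{eq:Psi}
\alpha\Box\Psi-\frac{\alpha^2}\delta|\nabla\Psi|^2\geq-\frac{\alpha\psi(v)+\delta}t.
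\end{equation}
Now $|\nabla F|^2\leq\frac{\lambda^2}{1-\delta}|\nabla v|^2+\frac{\alpha^2}\delta|\nabla\Psi|^2$. Adding (\ref{eq:v}) and (\ref{eq:Psi}), we obtain
\[
t\big(\Box F-|\nabla F|^2\big)\geq(1-\delta)^3\Big(\frac D2+\delta\ell a\Big)-\alpha\psi(v)+2\delta.
\]

If $v<\delta'$, then $\alpha\psi(v)\leq6v/\varepsilon_0\leq2\delta$, so the right-hand side is nonnegative. If $v\geq\delta'$, Theorem \ref{thm:gap} says that $a>\eta$ or $D\geq k-\delta$. In both cases $\frac D2+\delta\ell a\geq\frac k2(1-\delta)$. The first term is then at least $\alpha$, and the right-hand side is again nonnegative. Hence $\Box e^F\geq0$, and
\begin{equation}\label{eq:eF}
\int e^{F(\cdot,r)}\,d\nu_z^1\leq e^{F(z)}\leq(1+r)^{3\delta}e^{\Lambda h_z(\Lambda)}.
\end{equation}

Suppose $|Rm|(y,r)>L$. Then $(1+\ell)r|Rm|(y,r)>C_0$. By Proposition \ref{prop:eps} and monotonicity, $h^{-\ell b}(y,r)>\varepsilon_0$ for all $b\in[r,1+r]$. Therefore $\Psi(y,r)=\log\frac{1+r}r$ and
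\[
e^{F(y,r)}\geq\Big(\frac{1+r}r\Big)^\alpha r^{3\delta}.
\]
By (\ref{eq:eF}), the set of such $y$ has measure at most
\[
\Big(\frac r{1+r}\Big)^{\alpha-3\delta}e^{\Lambda h_z(\Lambda)}\leq L^{-p}e^{\Lambda h_z(\Lambda)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ancient}]
We have $h_z\leq\beta$ at every scale. Apply Theorem \ref{thm:main} with exponent $(1+p)/2$ and integrate the distribution function. This gives
\[
\int(\tau|Rm|)^p\,d\nu_z^\tau\leq1+\frac{2p}{1-p}e^{\Lambda\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:einstein}]
Consider the ancient solution $g(t)=-2(n-1)t\,g$ and the base points $z=(x,-1)$. The measure $\nu_z^\tau$ is the heat kernel measure of $g$ at time $\frac{\log(1+\tau)}{2(n-1)}$. It converges smoothly to the normalized volume measure as $\tau\to\infty$. Hence
\[
e^{\bar W(z)}=\Theta\,\Vol(S^n)\Big(\frac{n-1}{2\pi e}\Big)^{\frac n2}.
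\]
By Stirling's formula, the factor multiplying $\Theta$ tends to $\sqrt{2/e}$, so it has a universal positive lower bound. The average of $\nu_z^1$ over $x\in M$ is the normalized volume measure. Since $g(-2)=4(n-1)g$, Corollary \ref{cor:ancient} with $\tau=1$ gives the first inequality.

For the second, fix a point of $M$. Let $\mathcal W$ be the Weyl tensor there, and let $X,Y$ be independent standard Gaussian tangent vectors. Then
\[
\mathcal W(X,Y,Y,X)=|X\wedge Y|^2\big(\sec(X\wedge Y)-1\big).
\]
As $\mathcal W$ is trace-free, only four pairings survive in Wick's formula, and $\E\,\mathcal W(X,Y,Y,X)^2\leq4|\mathcal W|^2\leq4|Rm|^2$. The plane spanned by $X$ and $Y$ is uniformly distributed and independent of $|X\wedge Y|$. Moreover $\E|X\wedge Y|^4\geq n^2(n-1)^2$. Thus the mean of $(\sec-1)^2$ over the planes at this point is at most $16n^{-4}|Rm|^2$. By Jensen's inequality, the mean of $|\sec-1|^p$ is at most $(4n^{-2}|Rm|)^p$. Integrating over $M$ and using the first inequality completes the proof.
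\end{proof}

\begin{thebibliography}{99}

\bibitem{ABT} M. Arnaudon, R. O. Bauer and A. Thalmaier, \emph{A probabilistic approach to the Yang--Mills heat equation}, J. Math. Pures Appl. 81 (2002).

\bibitem{ACT} M. Arnaudon, K. A. Coulibaly and A. Thalmaier, \emph{Brownian motion with respect to a metric depending on time: definition, existence and applications to Ricci flow}, C. R. Math. Acad. Sci. Paris 346 (2008).

\bibitem{Ba} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{Bc} R. H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem{CN1} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).

\bibitem{CN2} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

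\bibitem{C3} B. Chow et al., \emph{The Ricci flow: techniques and applications. Part III}, Amer. Math. Soc., 2010.

\bibitem{CK} B. Chow and R. Koirala, \emph{The Fisher metric of the Ricci flow heat kernel}, arXiv:2608.14478.

\bibitem{CLN} B. Chow, P. Lu and L. Ni, \emph{Hamilton's Ricci flow}, Amer. Math. Soc., 2006.

\bibitem{Co} T. H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem{FL} H. Fang and Y. Li, \emph{Singular sets in noncollapsed Ricci flow limit spaces}, arXiv:2510.26317.

\bibitem{HaN} R. Haslhofer and A. Naber, \emph{Weak solutions for the Ricci flow I}, arXiv:1504.00911.

\bibitem{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\varepsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

\bibitem{MZ} Z. Ma and Y. Zhang, \emph{Perelman's entropy on ancient Ricci flows}, arXiv:2101.01233.

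\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Y} T. Yokota, \emph{Perelman's reduced volume and a gap theorem for the Ricci flow}, Comm. Anal. Geom. 17 (2009).

\bibitem{Z} Y. Zhang, \emph{Entropy, noncollapsing, and a gap theorem for ancient solutions to the Ricci flow}, arXiv:1702.05118.

\bibitem{L1} \emph{Bi-Lipschitz heat coordinates and $L^1$-curvature estimates for Ricci flows}, preprint, arXiv:2612.28094.

\end{thebibliography}

\end{document}
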